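# Uniqueness and domains of attraction of self-similar solutions to Smoluchowski's coagulation equation, including the Brownian kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** Niethammer and Velázquez proved that Smoluchowski's coagulation equation has self-similar solutions with tails $x^{-1-\rho}$. For an explicit class of non-solvable kernels, we prove that these solutions are unique and that they attract exactly the data with regularly varying mass distribution. For the Brownian kernel $(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3})$, and for $x^\gamma+y^\gamma$ with $0<\gamma\le 1/2$, the result covers every fat-tail exponent and also the finite-mass case. This proves the scaling hypothesis for these kernels. The main tool is a new Lyapunov functional for pairs of solutions.

## 1. Introduction and results

We consider
$$\partial_t f(t,x)=\frac12\int_0^xK(x-y,y)f(t,x-y)f(t,y)\,dy-f(t,x)\int_0^\infty K(x,y)f(t,y)\,dy,\tag{1}$$
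with $K$ homogeneous of degree $\gamma<1$. The *scaling hypothesis* asserts that solutions approach a unique self-similar profile.

### Previous results

**The constant kernel.** Menon and Pego [11] showed that there is one profile for each $\rho\in(0,1]$. It attracts exactly the data whose mass distribution is regularly varying with index $1-\rho$.

**Existence.** Finite-mass profiles for non-solvable kernels were constructed in [7, 8]. Niethammer and Velázquez [14] constructed fat-tailed profiles for continuous $K\le C(x^\gamma+y^\gamma)$ and $0\le\gamma<\rho<1$. Niethammer, Throm and Velázquez [12] treated singular kernels, including the Brownian one.

**Uniqueness.** For kernels $2+\varepsilon W$ of degree zero with $\varepsilon$ sufficiently small, finite-mass profiles are unique [13, 17]. Throm [16] proved the same for fat tails, with $\rho>1/2$ and $W$ analytic. Laurençot [9] proved uniqueness of the finite-mass profile for $2(xy)^{-\alpha}$, $\alpha>0$. The diagonal kernel is treated in [10]. For $x^\alpha y^\beta+x^\beta y^\alpha$, Cañizo and Mischler [5] obtained uniqueness conditional on the equality of certain moments.

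**Convergence.** Cañizo and Throm [6] proved the scaling hypothesis, with finite mass, for sufficiently small bounded perturbations of the constant kernel.

To my knowledge, uniqueness and convergence were both open for the Brownian kernel and for the sum and product kernels of degree $\gamma\in(0,1)$, for every $\rho$.

### Kernels

Let $\gamma\ge0$ and
$$K(x,y)=\sum_{\alpha\in P}k_\alpha\,x^\alpha y^{\gamma-\alpha},\qquad k_\alpha=k_{\gamma-\alpha}>0,$$
where $P\subset\mathbb R$ is finite and invariant under $\alpha\mapsto\gamma-\alpha$. Put $k_0=0$ if $0\notin P$, and define
$$\theta=\max P,\qquad \rho_0=\max(\gamma,\theta),\qquad \eta_K=\min\Big(1,\frac{2k_0}{K(1,1)}\Big).$$
Throughout, $\theta>0$, $\rho_0<\rho\le1$, and one of the following holds:

- **(I)** $\theta\le\frac13$ and $\rho<\dfrac{2-\theta-\eta_K\theta}{2-\eta_K}$.
- **(II)** $K=x^\gamma+y^\gamma$ with $\gamma\le\frac12$.

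The upper bound in (I) is always at least $1-\theta/2$. The condition $\rho>\rho_0$ is unavoidable: the self-similar scale grows only if $\rho>\gamma$, and the collision integral converges only if $\rho>\theta$. Here are some examples.

| Kernel | Parameters | Exponents covered |
|---|---|---|
| $(x^\theta+y^\theta)(x^{-\theta}+y^{-\theta})$ | $0<\theta\le1/3$ | all $\rho\in(\theta,1]$ |
| $x^\gamma+y^\gamma$ | $0<\gamma\le1/2$ | all $\rho\in(\gamma,1]$ |
| $(xy)^{\gamma/2}$ | $0<\gamma\le2/3$ | $\gamma<\rho<1-\gamma/4$ |
| $x^\alpha y^\theta+x^\theta y^\alpha$ | $-\theta\le\alpha\le\theta\le1/3$ | $\rho_0<\rho<1-\theta/2$ |

### Solutions and profiles

Measures live on $(0,\infty)$ and are nonnegative unless called signed. Weak convergence is tested against bounded continuous functions. With $\phi_q(x)=1-e^{-qx}$, set
$$B_\mu(q)=\int\phi_q\,d\mu,\qquad Q_\mu(q)=\frac12\iint K(x,y)\phi_q(x)\phi_q(y)\,\mu(dx)\mu(dy),\qquad m_\mu(R)=\int_{(0,R]}x\,d\mu .$$

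A *solution* is a measurable family $(\mu_t)_{t>0}$ such that $B(t,q)=B_{\mu_t}(q)$ is finite and, with $Q(t,q)=Q_{\mu_t}(q)$,
$$B(t_1,q)-B(t_2,q)=\int_{t_1}^{t_2}Q(t,q)\,dt\qquad(0<t_1<t_2,\ q>0).\tag{2}$$
This is the usual weak form of (1), tested with $\phi_q$. Approximation by polynomials in $e^{-x}$ recovers the weak form for all $C^2_c(0,\infty)$ test functions.

The *trace* of a solution is the monotone limit $B(0,q)=\lim_{t\downarrow0}B(t,q)$. The solution has *datum* $\mu_0$ if its trace is $B_{\mu_0}$. A trace is *admissible* if
$$B(0,q)\le Cq^{s_1}\quad(0<q\le1)\qquad\text{for some }s_1\in(\rho_0,1].\tag{3}$$
We use the same word for the solution and its datum. For a datum, it means that $\int\min(x,x^s)\,d\mu_0<\infty$ for some $s\in(\rho_0,1]$.

A *$\rho$-profile* is a measure $g$ with $m_g(R)\sim R^{1-\rho}$ as $R\to\infty$ and
$$R^2g(dR)=\Big[(1-\rho)\,m_g(R)+(\rho-\gamma)\iint_{x\le R<x+y}xK(x,y)\,g(dx)g(dy)\Big]dR.\tag{4}$$
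This is the standard integrated profile equation, normalised as in [14], where the unknown is $h=xg$. For $\rho=1$ the normalisation is unit mass.

Finally, define the rescaled measure $S_{T,\lambda}\mu$ by
$$\int\varphi\,dS_{T,\lambda}\mu=T\lambda^\gamma\int\varphi(x/\lambda)\,\mu(dx).$$

### Main results

**Theorem 1.** *Assume (I) or (II).*

*(a) There is exactly one $\rho$-profile $g_\rho$.*

*(b) Every admissible datum has at least one solution.*

*(c) Let $(\mu_t)$ be any solution with an admissible datum $\mu_0$. Then $m_{\mu_0}$ is regularly varying at infinity with index $1-\rho$ if and only if there is a function $\lambda(t)>0$ such that*
$$x^s\,S_{t,\lambda(t)}\mu_t\to x^sg_\rho\quad\text{weakly as }t\to\infty,\qquad\text{for every }s\in(\gamma,\rho).\tag{5}$$
*In that case one can take any $\lambda(t)\to\infty$ with $t\lambda^{\gamma-1}m_{\mu_0}(\lambda)\to1$.*

**Corollary 2.** *For the Brownian kernel, Theorem 1 holds for all $\rho\in(\frac13,1]$, and (5) extends to $-\frac13<s<\rho$. If $\int x\,d\mu_0=1$, then*
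$$x^sS_{t,t}\mu_t\to x^sg_1\quad\text{weakly, for }-\tfrac13<s\le1 .$$
*For densities this says that $t^2f(t,tx)\to g_1(x)$ weakly. If also $\int x^s\,d\mu_0<\infty$ for some $s>\frac43$, then*
$$\int_0^\infty\big|B_{S_{t,t}\mu_t}(q)-B_{g_1}(q)\big|^2q^{-8/3}\,dq\le Ct^{-1/3}\qquad(t\ge1).$$

If $P\subset[0,\gamma]$ and $\rho<1$, uniqueness identifies $g_\rho$ with the profile of [14]. It therefore has a continuous density asymptotic to $(1-\rho)x^{-1-\rho}$. For the Brownian kernel the same property follows from [15].

Theorem 1 does not cover every kernel for which [14] proves existence. In particular, it leaves open the sum kernel with $\gamma>1/2$ and the product kernel with $\rho$ near $1$.

### Method

We show that a weighted $L^2$ distance between the transforms $B$ of two solutions does not increase, where the weight depends on the solutions. This distance scales like a positive power of time, so only one solution has a given power-law trace. Compactness then gives existence and convergence.

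The use of $B$ and of regular variation follows [11]. Transform distances that contract under rescaling were used for solvable kernels in [4]. Deducing asymptotics from uniqueness for a singular trace is the classical rescaling method for parabolic equations. The new ingredients are Propositions 8 and 9.

## 2. Preliminary estimates

Our assumptions give $P\subset[\gamma-\theta,\theta]\subset[-\theta,\theta]$, $\gamma\le\min(2\theta,\frac23)$ and $\rho_0<1+\gamma-\theta$. Since
$$K=(xy)^{\gamma/2}\sum_\alpha k_\alpha\cosh\big((\alpha-\tfrac\gamma2)\log\tfrac xy\big),$$
we have
$$K(1,1)(xy)^{\gamma/2}\le K(x,y)\le\tfrac12K(1,1)\big(x^\theta y^{\gamma-\theta}+x^{\gamma-\theta}y^\theta\big).\tag{6}$$

For a measure $\mu$ put $M_s=\int x^s\,d\mu$ and $A_\alpha(q)=\int x^\alpha\phi_q\,d\mu$. The functions $A_\alpha$ are increasing and concave, and
$$B=A_0,\qquad Q=\frac12\sum_{\alpha\in P}k_\alpha A_\alpha A_{\gamma-\alpha}.$$
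For $0<s<1$ and $c_s=s/\Gamma(1-s)$,
$$x^s=c_s\int_0^\infty\phi_p(x)p^{-1-s}dp,\qquad M_s=c_s\int_0^\infty B(p)p^{-1-s}dp.\tag{7}$$
From $\phi_q(x)\le\min(1,qx)$ we get
$$A_\alpha(q)\le q^{s-\alpha}M_s\qquad(\alpha\le s\le1+\alpha),\tag{8}$$
$$B(1)\le\varepsilon^{-\theta}A_\theta(1)+\varepsilon^{1-s}M_s\qquad(s<1,\ \varepsilon>0).\tag{9}$$
When finite, these transforms are analytic in $\operatorname{Re}q>0$, where $|\phi_q|\le4\phi_{|q|}$.

Under $S_{T,\lambda}$, the quantities $A_\alpha(q)$, $M_s$ and $Q(q)$ become
$$T\lambda^{\gamma-\alpha}A_\alpha(q/\lambda),\qquad T\lambda^{\gamma-s}M_s,\qquad T^2\lambda^\gamma Q(q/\lambda).$$
Hence $t\mapsto S_{T,\lambda}\mu_{Tt}$ is a solution whenever $(\mu_t)$ is. We write
$$\ell=\ell(t)=t^{1/(\rho-\gamma)},\qquad\kappa=\Gamma(2-\rho)/\rho,\qquad\rho_1=\rho+\min(\rho-\gamma,1-\theta).$$

The derivative $B_\mu'$ is the Laplace–Stieltjes transform of $m_\mu$. For slowly varying $L$, Karamata's Tauberian theorem and the monotone density theorem [3, §1.7] give
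$$m_\mu(R)\sim R^{1-\rho}L(R)\ \ (R\to\infty)\iff B_\mu(q)\sim\kappa q^\rho L(1/q)\ \ (q\to0).\tag{10}$$

**Lemma 3.** *A measure $g$ is a $\rho$-profile if and only if $B(t,q)=\ell^{-\rho}B_g(\ell q)$ defines a solution with trace $\kappa q^\rho$.*

*Proof.* By (10), the trace condition is equivalent to the normalisation of $g$. Equation (2) is equivalent to
$$\rho B_g-qB_g'=(\rho-\gamma)Q_g.$$
Integrate (4) against the positive function
$$-\partial_R\big(\phi_q(R)/R\big)=\int_0^qpe^{-pR}dp.$$
The left side gives $B_g-qB_g'$. By Tonelli's theorem and symmetrisation, the right side gives $(1-\rho)B_g+(\rho-\gamma)Q_g$. So (4) implies the displayed equation. The converse follows from uniqueness of Laplace transforms. ∎

**Lemma 4.** *For $\rho_0<s<\rho_1$ we have $Q_\mu(q)\le Cq^s$. The constant depends on $\mu$ only through bounds for finitely many moments of orders in $(\gamma,\rho)$.*

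*Proof.* Let $I_\alpha=\big(\max(\gamma,\alpha),\min(\rho,1+\alpha)\big)$. For each $\alpha\in P$ this interval is nonempty, and $I_\alpha+I_{\gamma-\alpha}\supset(\gamma+\rho_0,\gamma+\rho_1)$. Write $s+\gamma=s'+s''$ with $s'\in I_\alpha$ and $s''\in I_{\gamma-\alpha}$. By (8), $A_\alpha A_{\gamma-\alpha}\le q^sM_{s'}M_{s''}$. ∎

**Lemma 5.** *Every solution satisfies $B(t,q)\le Cq^\gamma/t$, with $C$ depending only on $K$.*

*Proof.* By (2), (6) and concavity, for $p\ge q$,
$$\int_t^\infty A_{\gamma/2}(\tau,p)^2d\tau\le CB(t,p)\le C\frac pqB(t,q).$$
Restricting the following integral to $p\ge\max(q,1/x)$ shows that
$$\phi_q(x)\le Cq\int_q^\infty(px)^{\gamma/2}\phi_p(x)p^{-2}dp.$$
Integrate against $\mu_\tau$ and apply Minkowski's inequality in $L^2(d\tau)$. Since $\gamma<1$,
$$N(t):=\int_t^\infty B(\tau,q)^2d\tau\le Cq^\gamma B(t,q).$$
Thus $N'\le-cq^{-2\gamma}N^2$, so $N(t)\le Cq^{2\gamma}/t$. Finally, $\frac t2B(t,q)^2\le N(t/2)$. ∎

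We record two consequences.

**Power-law traces.** Suppose $B(0,q)\le Cq^\rho$ for all $q>0$. Then the transform of $S_{t,\ell}\mu_t$ is at most $C\min(q^\rho,q^\gamma)$. By (7),
$$M_s(t)\le C\ell^{s-\rho}\qquad(\gamma<s<\rho).\tag{11}$$
Lemma 4 gives $|Q(t,q)|\le Ct^{-1}\ell^{s-\rho}|q|^s$ for $\rho_0<s<\rho_1$. Integrating in time and continuing analytically,
$$|B(0,q)-B(t,q)|\le C\ell^{s-\rho}|q|^s\qquad(\rho<s<\rho_1,\ \operatorname{Re}q>0).\tag{12}$$

**Admissible traces.** Suppose only (3). Then $B(t,q)\le C\min(q,q^\gamma/t)$ for $q\ge1$, so (7) gives
$$M_s(t)\le C\big(1+t^{-\frac{1-s}{1-\gamma}}\big)\qquad(\gamma<s<s_1).\tag{13}$$
Take $\rho_0<s_0\le s<s_1$ with $s_0<1+\gamma-\theta$. For $0\le\beta\le\theta$,
$$x^\beta\phi_q(x)\le q^{-\beta}\max(q,q^s)\min(x,x^s),$$
and
$$\int\min(x,x^s)\,d\mu_t\le C\int_0^1B(t,p)p^{-1-s}dp\le C.$$
In each product $A_\alpha A_{\gamma-\alpha}$, one index is nonnegative. Bound that factor as above, and bound the other by (8) with exponent $s_0$. This gives
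$$Q(t,q)\le C\big(1+t^{-\frac{1-s_0}{1-\gamma}}\big)\,q^{s_0-\gamma}\max(q,q^s).\tag{14}$$
The right side is integrable at $t=0$.

**Lemma 6.** *Let $\mu^n$ be solutions that satisfy (3) uniformly and whose traces converge pointwise to $B_0$. Then, along a subsequence, $x^s\mu^n_t\to x^s\mu_t$ weakly for all $t>0$ and $s\in(\gamma,s_1)$, where $\mu$ is a solution with trace $B_0$.*

*Proof.* By (14), the functions $B^n(\cdot,q)$ are equicontinuous on $[0,\infty)$. They are also concave and locally bounded in $q$. Hence a subsequence converges at every $(t,q)$.

Fix $t>0$ and $s\in(\gamma,s_1)$. By (13), applied on both sides of $s$, the measures $x^s\mu_t^n$ are bounded and tight. Since $B$ determines the measure, they converge weakly.

The functions $x^{\alpha-s_0}\phi_q(x)$, for $\alpha\in P\cup\{0\}$, are bounded and continuous. Thus $Q^n\to Q$ pointwise. By (14) we can pass to the limit in $B^n(0,q)-B^n(t,q)=\int_0^tQ^n\,d\tau$. ∎

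**Existence of solutions.** For positive integers, $K(i,j)\le C(i+j)$. Under this bound, the discrete coagulation equation with finite-mass data has a global nonnegative solution whose mass is at most the initial mass [1, §2]. Then $\sum_{i,j}K(i,j)f_if_j$ is bounded, so this solution satisfies (2). By homogeneity, the same holds on each lattice $n^{-1}\mathbb N$.

Given an admissible $\mu_0$, restrict it to $[1/n,n]$ and push it forward by $x\mapsto\lfloor nx\rfloor/n$. The resulting transforms are at most $B_{\mu_0}$ and converge to it. Lemma 6 now proves **Theorem 1(b)**.

In particular, there is a solution with trace $\kappa q^\rho$. For $\rho<1$, take $\mu_0=(1-\rho)x^{-1-\rho}dx$. For $\rho=1$, apply Lemma 6 to the data $n\delta_{1/n}$.

For a signed measure $\nu$, write
$$D_\alpha(q)=\int x^\alpha\phi_q\,d\nu,\qquad D=D_0.$$
Let $\Sigma_\omega=\{q\ne0:|\arg q|<\omega\}$, where $0<\omega\le\pi/2$.

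**Lemma 7.** *Let $|\alpha|<1$, $\max(\alpha,0)<s<1+\alpha$ and $\int(1+x^\alpha)\phi_1\,d|\nu|<\infty$. If $|D(q)|\le|q|^s$ on $\Sigma_\omega$, then $|D_\alpha(q)|\le C|q|^{s-\alpha}$ on $\Sigma_{\omega/2}$, with $C=C(\alpha,s,\omega)$.*

*Proof.* The case $\alpha=0$ is trivial. For $\alpha>0$, (7) and the identity $\phi_p\phi_q=\phi_p+\phi_q-\phi_{p+q}$ give
$$D_\alpha(q)=c_\alpha\int_0^\infty\big[D(q)+D(p)-D(p+q)\big]p^{-1-\alpha}dp.\tag{15}$$
Cauchy's estimate gives $|D'(q)|\le C|q|^{s-1}$ on $\Sigma_{\omega/2}$. So the bracket is $O(p^s+p|q|^{s-1})$ for $p\le|q|$, and $O(|q|^s+|q|p^{s-1})$ for $p\ge|q|$.

For $\alpha<0$, the identity $e^{-px}\phi_q=\phi_{p+q}-\phi_p$ gives
$$D_\alpha(q)=\frac1{\Gamma(-\alpha)}\int_0^\infty\big[D(p+q)-D(p)\big]p^{-1-\alpha}dp.$$
This bracket is $O(|q|^s)$ for $p\le|q|$, and $O(|q|p^{s-1})$ for $p\ge|q|$. In both cases, integration gives the claim. ∎

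## 3. A positivity inequality

**Proposition 8.** *Assume one of the following:*

- *$0<\theta\le\frac13$, and $a\in C^1(0,\infty)$ satisfies $0\le qa'(q)\le a(q)$;*
- *$0<\theta\le\frac12$ and $a\equiv1$.*

*Then, for $|\alpha|\le\theta$ and every finite signed measure $\nu$ with compact support in $(0,\infty)$,*
$$\int_0^\infty a(q)\,D(q)\,D_\alpha(q)\,q^{\theta-3}\,dq\ge0.\tag{16}$$

*Proof.* Steps 1–3 treat $\alpha=\theta$.

**Step 1: a series for $D_\theta$.** Put $q=e^z$ and $h(z)=D(q)/q$. A dot denotes $d/dz$. Then
$$h=O(\min(1,e^{-z})),\qquad\dot h=O(e^{-|z|}),\qquad0\le\dot a\le a,\qquad a=O(\max(1,e^z)).$$
Let $\beta=1-\theta$ and $d_n=n-1+\theta$ for $n\ge1$. Define
$$h_n(z)=d_n\int_0^\infty e^{-d_nv}h(z+v)\,dv,\qquad r(z)=\beta\int_0^\infty e^{-\beta v}h(z-v)\,dv.$$
These averages satisfy
$$\dot h_n=-d_n(h-h_n),\qquad\dot r=\beta(h-r).\tag{17}$$

For fixed $q$, let $F(p)=D(p)-pD(q)/q$. The bracket in (15) equals $F(p)-F(p+q)$. Truncate the integral at $p=L$, shift the variable in the second term, and let $L\to\infty$. The leftover term is $O(L^{-\theta})$, so
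$$\frac{D_\theta(q)}{c_\theta}=\int_0^qF(p)p^{-1-\theta}dp-\int_q^\infty F(p)\big[(p-q)^{-1-\theta}-p^{-1-\theta}\big]dp.$$
Expand $(1-\xi)^{-1-\theta}=1+\sum_{n\ge1}b_n\xi^n$. Here $b_n>0$, $b_1=1+\theta$ and $b_n=O(n^\theta)$. Since $F(p)=p\,(h(\log p)-h(z))$, we obtain
$$D_\theta(q)=c_\theta\,q^{1-\theta}\Big[\frac{r-h}\beta+\sum_{n\ge1}\frac{b_n}{d_n}(h-h_n)\Big].$$
The integral in (16) therefore equals $c_\theta\mathcal I$, where
$$\mathcal I=\frac1\beta\int_{\mathbb R}ah(r-h)\,dz+\sum_{n\ge1}\frac{b_n}{d_n}\int_{\mathbb R}ah(h-h_n)\,dz.$$
The interchange is valid because $ah$ is bounded, $\|h-h_n\|_{L^1}\le\|\dot h\|_{L^1}/d_n$, and $\sum b_n/d_n^2<\infty$.

**Step 2: integration by parts.** As $z\to+\infty$, we have $h_n=O(e^{-z})$ and $r=O(e^{-\beta z})$. Under either hypothesis, $ah_n^2$ and $ar^2$ therefore decay exponentially. We use (17) and discard the nonnegative boundary terms at $-\infty$:
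$$\int ah(h-h_n)\ge\int a(h-h_n)^2+\frac1{2d_n}\int\dot a\,h_n^2\ \ge0,$$
$$\int ah(r-h)\ge-\int a(h-r)^2+\frac1{2\beta}\int\dot a\,r^2.$$
Drop the terms with $n\ge2$, and set $Y=h-h_1$, $W=h_1-r$ and $u=1/\beta$. Then
$$\mathcal I\ge\int a\Big[\frac{1+\theta}\theta Y^2-u(Y+W)^2\Big]+\int\dot a\Big[\frac{1+\theta}{2\theta^2}h_1^2+\frac{u^2}2r^2\Big].$$

By (17), $\dot W=-(Y+W/u)$. Also $aW^2\to0$ at both ends, since $h_1$ and $r$ have the same limit at $-\infty$. Hence
$$0=-2\int\frac{d}{dz}(aW^2)=\int\big[4aW(Y+W/u)-2\dot aW^2\big].$$
Adding this identity gives
$$\mathcal I\ge\int a\Big[\Big(1+\frac1\theta-u\Big)Y^2+2(2-u)YW+\Big(\frac4u-u\Big)W^2\Big]+\int\dot a\Big[\frac{1+\theta}{2\theta^2}h_1^2+\frac{u^2}2r^2-2W^2\Big].\tag{18}$$

**Step 3: the total integrand is nonnegative.** Suppose first that $a\equiv1$ and $\theta\le\frac12$. Then $1\le u\le2$, so $1+\frac1\theta-u\ge1$ and $\frac4u-u\ge(2-u)^2$. The first bracket in (18) is nonnegative, and the second integral vanishes.

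Now let $\theta\le\frac13$. Then $1\le u\le\frac32$, $1+\frac1\theta-u\ge\frac52$ and $\frac{1+\theta}{2\theta^2}\ge6\ge\frac83u^2$. By Cauchy–Schwarz,
$$\tfrac83h_1^2+\tfrac12r^2\ge\tfrac8{19}W^2.$$
The second bracket in (18) is thus at least $-(2-\frac8{19}u^2)W^2$, a nonpositive quantity. Since $0\le\dot a\le a$,
$$\mathcal I\ge\int a\Big[\frac52Y^2+2(2-u)YW+\Big(\frac4u-u-2+\frac{8u^2}{19}\Big)W^2\Big]\ge\Phi(u)\int aW^2,$$
where
$$\Phi(u)=\frac4u-u-2+\frac{8u^2}{19}-\frac25(2-u)^2.$$
On $[1,\frac32]$ we have $\Phi'\le-\frac{16}9-1+\frac{24}{19}+\frac45<0$, and $\Phi(\frac32)=\frac4{285}>0$. So $\mathcal I\ge0$.

**Step 4: general $\alpha$.** Twice the integral in (16) equals $\iint G_\alpha\,d\nu\,d\nu$, for the continuous kernel
$$G_\alpha(x,y)=(x^\alpha+y^\alpha)\int_0^\infty a(q)\phi_q(x)\phi_q(y)q^{\theta-3}dq.$$
We have shown that $G_\theta$ is positive semidefinite. With $v=\frac\theta2\log(x/y)$ and $b=\alpha/\theta$,
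$$G_\alpha(x,y)=G_\theta(x,y)\,(xy)^{(\alpha-\theta)/2}\,\frac{\cosh bv}{\cosh v}.$$
The last factor is a classical positive definite function of $v$ (see [2]). Indeed, it equals $1$ for $|b|=1$, and for $|b|<1$ its Fourier transform is
$$\frac{2\pi\cos(\pi b/2)\cosh(\pi\xi/2)}{\cosh\pi\xi+\cos\pi b}>0.$$
By the Schur product theorem, $G_\alpha$ is positive semidefinite. ∎

## 4. The Lyapunov functional

For two measures $\mu^1,\mu^2$, let $D_\alpha$ denote the transforms of $\mu^1-\mu^2$. Let $\bar A_\alpha$ and $\bar B$ denote those of $\mu^1+\mu^2$. Fix $\eta\in[0,\eta_K]$ and define
$$\mathcal E(\mu^1,\mu^2)=\int_0^\infty w(q)\,D(q)^2\,q^{\theta-3}\,dq,\qquad w=\begin{cases}\bar A_\theta^{-\eta}&\text{in case (I)},\\ \bar B^{-1}&\text{in case (II)}.\end{cases}$$

**Proposition 9.** *Let $\mu^1,\mu^2$ be admissible solutions, let $0<t_1<t_2$, and suppose $\mu^1_{t_2}+\mu^2_{t_2}\neq0$. Assume that, for some $s>1$ and some $\omega$,*
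$$|D(t,q)|\le C|q|^s\qquad(t\in[t_1,t_2],\ q\in\Sigma_\omega).\tag{19}$$
*Then $\mathcal E(\mu^1_{t_2},\mu^2_{t_2})\le\mathcal E(\mu^1_{t_1},\mu^2_{t_1})$.*

*Proof.* All bounds below are uniform in $t\in[t_1,t_2]$. By (8) and (13), each $\bar A_\alpha(t,q)$, $\alpha\in P$, is bounded for fixed $q$. Also $\bar B(t,1)\ge\bar B(t_2,1)>0$, so (9) gives $\bar A_\theta(t,1)\ge c>0$.

Subtracting the two equations and using $k_\alpha=k_{\gamma-\alpha}$, we find
$$\partial_tD=-\frac12\sum_{\alpha\in P}k_\alpha\bar A_{\gamma-\alpha}D_\alpha.\tag{20}$$
Fix $q>0$ and put $H(t)=k_0\int_{t_1}^t\bar A_\gamma(\tau,q)\,d\tau$, with $H=0$ if $k_0=0$.

**Step 1: $we^{-H}$ is nonincreasing in $t$.** In case (II), each solution satisfies $\partial_tB=-A_\gamma B$. Hence $\partial_t\bar B\ge-\bar A_\gamma\bar B$, which is the claim.

In case (I) we may assume $\eta>0$, so that $k_0>0$. The function $\psi=\phi_p\phi_q=\phi_p+\phi_q-\phi_{p+q}$ is a valid test function by (2). It satisfies
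$$\begin{aligned}\psi(x)+\psi(y)-\psi(x+y)={}&\phi_p(x+y)\phi_q(x)\phi_q(y)-\phi_q(x)\big[\phi_p(x+y)-\phi_p(x)\big]\\&-\phi_q(y)\big[\phi_p(x+y)-\phi_p(y)\big]\\ \le{}&\phi_q(x)\phi_q(y)\big[\phi_p(x)+\phi_p(y)-\phi_p(x+y)\big].\end{aligned}$$
Integrate the resulting inequality for $\int\psi\,d\mu_t$ against $c_\theta p^{-1-\theta}dp$. The last bracket becomes $x^\theta+y^\theta-(x+y)^\theta$, which is at most $\min(x,y)^\theta$. By (6),
$$K(x,y)\min(x,y)^\theta\le\tfrac12K(1,1)\big(x^\theta y^\gamma+x^\gamma y^\theta\big).$$
So each solution satisfies, for $t<t'$,
$$A_\theta(t)\le A_\theta(t')+\tfrac12K(1,1)\int_t^{t'}A_\gamma A_\theta\,d\tau.$$
Add the two inequalities and apply Gronwall's lemma backwards in time:
$$\bar A_\theta(t)\le\bar A_\theta(t')\exp\Big(\tfrac12K(1,1)\int_t^{t'}\bar A_\gamma\,d\tau\Big).$$
The claim follows because $\frac12\eta K(1,1)\le k_0$.

**Step 2: a pointwise inequality.** By (20),
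$$\partial_t(e^HD^2)=-e^H\sum_{\alpha\in P\setminus\{0\}}k_\alpha\bar A_{\gamma-\alpha}DD_\alpha.$$
Multiply by the nonincreasing function $we^{-H}$ and integrate by parts in time. With $a_\alpha=w\bar A_{\gamma-\alpha}$, this gives
$$wD^2\Big|_{t_1}^{t_2}\le-\sum_{\alpha\in P\setminus\{0\}}k_\alpha\int_{t_1}^{t_2}a_\alpha DD_\alpha\,dt.\tag{21}$$

**Step 3: the weights $a_\alpha$ satisfy the hypotheses of Proposition 8.** In case (II), the only weight is $a_\gamma\equiv1$.

In case (I), put $e_\beta=q\bar A_\beta'/\bar A_\beta$. This is the mean of the decreasing function
$$x\mapsto\frac{qx}{e^{qx}-1}\in(0,1)$$
under the probability measure proportional to $x^\beta\phi_q\,(\mu^1_t+\mu^2_t)$. Reweighting by an increasing function cannot raise this mean, by Chebyshev's association inequality. Thus $0\le e_\theta\le e_{\gamma-\alpha}\le1$, and
$$qa_\alpha'/a_\alpha=e_{\gamma-\alpha}-\eta e_\theta\in[0,1].$$

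**Step 4: integration in $q$.** It remains to extend (16) to $\nu=\mu^1_t-\mu^2_t$ and to justify Fubini's theorem. For $\varepsilon\ge0$, let $D^\varepsilon_\alpha$ be the transforms of $e^{-\varepsilon x}\nu$. Then
$$D_\alpha^\varepsilon(q)=D_\alpha(q+\varepsilon)-D_\alpha(\varepsilon).$$
We bound $Z=a_\alpha|D^\varepsilon D^\varepsilon_\alpha|q^{\theta-3}$ uniformly in $\varepsilon$ and $t$. Let $\delta>0$ be small.

For $q\ge1$, Lemma 5 gives $\bar B\le Cq^\gamma$. Applying (8) with an exponent just above $\max(\gamma,\beta)$ gives $\bar A_\beta\le Cq^{\theta+\delta}$ for all $\beta\in P$. Also $w\le C$. Hence
$$Z\le a_\alpha\bar B\bar A_\alpha q^{\theta-3}\le\begin{cases}Cq^{5\theta+2\delta-3}&\text{in case (I)},\\Cq^{3\theta+\delta-3}&\text{in case (II)}.\end{cases}$$
Both bounds are integrable at infinity.

For $q\le1$, the increasing function $a_\alpha$ is bounded. By Lemma 5 and (19), $|D|\le C|q|^{s'}$ on $\Sigma_\omega$ for every $s'\in[\gamma,s]$. Put $\sigma=1-\theta+\delta<1$. Lemma 7, with exponent $\sigma+\alpha\in(\gamma,s]$, gives $|D_\alpha|\le C|q|^\sigma$ on $\Sigma_{\omega/2}$. By Cauchy's estimate, $|D'|\le C$ and $|D_\alpha'|\le Cq^{\sigma-1}$ on $(0,\infty)$. Therefore
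$$|D^\varepsilon|\le Cq,\qquad|D_\alpha^\varepsilon|\le Cq^\sigma,\qquad Z\le Cq^{\delta-1}.$$

Now fix $\varepsilon>0$ and apply (16) to the restriction of $e^{-\varepsilon x}\nu$ to $[1/n,n]$. Its transforms are at most $C_\varepsilon q$ in modulus, and are also bounded by $\bar B$ and $\bar A_\alpha$ respectively. So we may let $n\to\infty$ by dominated convergence. The bounds on $Z$ then allow $\varepsilon\to0$, giving
$$\int_0^\infty a_\alpha DD_\alpha\,q^{\theta-3}\,dq\ge0.$$
Finally, multiply (21) by $q^{\theta-3}$ and integrate. The bounds on $Z$ justify Fubini's theorem. ∎

## 5. Uniqueness for a power-law trace

**Proposition 10.** *There is exactly one solution with trace $\kappa q^\rho$.*

*Proof.* Existence was shown in Section 2. Let $\mu^1,\mu^2$ be two such solutions.

**Step 1: the difference is small near $q=0$.** Call $s$ *good* if, for some $C$ and $\omega$,
$$|D(t,q)|\le C\ell^{s-\rho}|q|^s\qquad(t>0,\ q\in\Sigma_\omega).$$
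The good exponents form an interval, which contains $[\gamma,\rho]$ by Lemma 5. Let $\bar s\ge\rho$ be its supremum. We claim that
$$\bar s\ge1+\rho-\theta.\tag{22}$$

Let $\rho<s<\min(\bar s+\rho-\gamma,\,1+\rho-\theta)$. For each $\alpha\in P$ we can write $s+\gamma=s'+s''$ with
$$\max(\gamma,\alpha)<s'<\min(\bar s,1+\alpha),\qquad s''\in I_{\gamma-\alpha},$$
where $I_{\gamma-\alpha}$ is the interval from Lemma 4. Bound $D_\alpha$ by Lemma 7 with the good exponent $s'$. Bound $\bar A_{\gamma-\alpha}$ by (8) and (11) with exponent $s''$. On some sector, we obtain
$$|\bar A_{\gamma-\alpha}D_\alpha|\le C\ell^{s'+s''-2\rho}|q|^s=Ct^{-1}\ell^{s-\rho}|q|^s.$$
This is integrable at $t=0$. Since $D(0,q)=0$, integrating (20) and continuing analytically shows that $s$ is good. If (22) failed, we could choose $s>\bar s$, a contradiction.

As $\rho>\theta$, (22) shows that (19) holds on every compact time interval in $(0,\infty)$.

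**Step 2: the rescaled functional is bounded.** In case (I), choose $\eta=0$ if $\rho<1-\theta/2$, and $\eta=\eta_K$ otherwise. Then
$$\eta<2\rho-\theta,\qquad\zeta:=2-\theta-\eta\theta-(2-\eta)\rho>0.\tag{23}$$
For the first inequality, note that $\rho\ge1-\theta/2$ implies $2\rho-\theta\ge\frac43$. In case (II), put $\zeta=2-\theta-\rho>0$.

Let $\hat\mu^i_t=S_{t,\ell}\mu^i_t$, and mark the corresponding transforms with hats. In both cases, a change of variables gives
$$\mathcal E(\mu^1_t,\mu^2_t)=\ell^{\zeta}\,\mathcal E(\hat\mu^1_t,\hat\mu^2_t).\tag{24}$$

The following bounds are uniform in $t>0$. By (12), $\hat B^i(q)\ge\kappa q^\rho-Cq^s$ for some $s>\rho$. By monotonicity in $q$,
$$\hat B^i(q)\ge c\min(q^\rho,1).$$
Then (9), (11) and concavity give
$$\hat A^i_\theta(q)\ge c\min(q,1).$$

For $q\ge1$, the integrand of $\mathcal E(\hat\mu^1_t,\hat\mu^2_t)$ is therefore at most $Cq^{2\gamma+\theta-3}$. This is integrable because $2\gamma+\theta\le\frac53$.

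For $q\le1$, Step 1 gives $|\hat D|\le Cq^s$ for every $s<1+\rho-\theta$. The integrand is at most $Cq^{2s-\eta+\theta-3}$ in case (I), and at most $Cq^{2s-\rho+\theta-3}$ in case (II). Take $s$ close to $1+\rho-\theta$. The first bound is then integrable by (23), and the second because $\rho>\theta$.

Thus $\mathcal E(\hat\mu^1_t,\hat\mu^2_t)\le C$ for all $t>0$.

**Step 3: conclusion.** By Proposition 9 and (24), for $0<t_1<t$,
$$\mathcal E(\mu^1_t,\mu^2_t)\le C\ell(t_1)^\zeta.$$
Letting $t_1\to0$ gives $D(t,\cdot)=0$, so $\mu^1_t=\mu^2_t$. ∎

## 6. Proofs of the main results

Let $\mu^*$ be the solution in Proposition 10, with transform $B^*$.

### Theorem 1(a)

For every $T>0$, the solution $t\mapsto S_{T,\ell(T)}\mu^*_{Tt}$ also has trace $\kappa q^\rho$. It therefore equals $\mu^*$. Hence
$$B^*(t,q)=\ell^{-\rho}B^*(1,\ell q),$$
and $g_\rho=\mu_1^*$ is a $\rho$-profile by Lemma 3. By the same lemma, every $\rho$-profile generates a solution with trace $\kappa q^\rho$, and so equals $g_\rho$. ∎

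### Theorem 1(c): regular variation implies convergence

Suppose $m_{\mu_0}$ is regularly varying with index $1-\rho$. Since $\rho>\gamma$, we can choose $\lambda=\lambda(T)\to\infty$ with $T\lambda^{\gamma-1}m_{\mu_0}(\lambda)\to1$.

By (10), the solutions $\mu^T_t=S_{T,\lambda(T)}\mu_{Tt}$ have traces
$$T\lambda^\gamma B_{\mu_0}(q/\lambda)\to\kappa q^\rho.$$
By Potter's bounds [3, Theorem 1.5.6], they satisfy (3) uniformly for large $T$, for each $s_1\in(\rho_0,\rho)$. By Lemma 6 and Proposition 10, every sequence $T_n\to\infty$ has a subsequence along which $\mu^{T_n}$ converges to $\mu^*$. Evaluating at $t=1$ gives (5). ∎

### Theorem 1(c): convergence implies regular variation

Assume (5) and write $\tilde\mu_t=S_{t,\lambda(t)}\mu_t$.

**The scale $\lambda$ is regularly varying.** Fix $s\in(\rho_0,\rho)$ and put $J(\mu)=c_s\int_0^\infty Q_\mu(q)q^{-1-s}dq$. By (2) and (7), $M_s'(t)=-J(\mu_t)$ for almost every large $t$.

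By (5), $Q_{\tilde\mu_t}\to Q_{g_\rho}$ pointwise. Lemma 4, applied with exponents on both sides of $s$, then gives $J(\tilde\mu_t)\to J(g_\rho)$. Therefore
$$-\frac{tM_s'(t)}{M_s(t)}=\frac{J(\tilde\mu_t)}{M_s(\tilde\mu_t)}\longrightarrow\frac{J(g_\rho)}{M_s(g_\rho)}=\frac{\rho-s}{\rho-\gamma}.$$
The last value is read off from $M_s(\mu^*_t)=\ell^{s-\rho}M_s(g_\rho)$.

It follows that $M_s(t)$ is regularly varying. Moreover, (5) gives
$$\lambda(t)\sim\big(tM_s(t)/M_s(g_\rho)\big)^{1/(s-\gamma)}.$$
We may thus assume that $\lambda$ is continuous and regularly varying with index $1/(\rho-\gamma)$.

**Regular variation at a positive time.** Now fix $s\in(\rho,\rho_1)$. By Lemma 4, there is $t_0$ such that
$$Q(t,q)\le Ct^{-2}\lambda(t)^{s-\gamma}q^s\qquad(t\ge t_0).$$
Karamata's integral theorem [3, §1.5] gives, for $\varepsilon>0$,
$$\limsup_{T\to\infty}\ T\lambda(T)^\gamma\int_{t_0}^{\varepsilon T}Q\big(t,q/\lambda(T)\big)\,dt\le Cq^s\varepsilon^{\frac{s-\rho}{\rho-\gamma}}.$$
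Also, (5) and the regular variation of $\lambda$ give
$$T\lambda(T)^\gamma B\big(\varepsilon T,q/\lambda(T)\big)\to B^*(\varepsilon,q).$$
Use (2) and let $\varepsilon\to0$. We obtain $T\lambda(T)^\gamma B(t_0,q/\lambda(T))\to\kappa q^\rho$. So $B(t_0,\cdot)$ is regularly varying at $0$ with index $\rho$.

**Back to time zero.** Fix $s_0$ as in (14) and put $\delta=(s_0-\gamma)/2>0$. By (14), for any $s_1\in(s_0,1]$ and as $q\to0$,
$$B(0,q)=O(q^{s_1})\quad\Longrightarrow\quad B(0,q)-B(t_0,q)=O(q^{s_1+\delta}).$$
Starting from (3), iteration gives $B(0,q)=O(q^{s_1})$ for every $s_1<\rho$. One more application gives $B(0,q)\sim B(t_0,q)$. By (10), $m_{\mu_0}$ is regularly varying with index $1-\rho$. ∎

### Corollary 2

The Brownian kernel is $2+(x/y)^{1/3}+(y/x)^{1/3}$. Here $\gamma=0$, $\theta=\frac13$, $k_0=2$ and $K(1,1)=4$. Thus $\eta_K=1$, and the condition in (I) reads $\rho<\frac43$, which always holds.

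**Negative moments.** Consider the rescaled solutions $\mu^T$ used above. By Lemma 5, $M_0(t)=B(t,\infty)\le C/t$. Letting $q\to\infty$ in (2) gives
$$\int_{1/2}^1M_{1/3}\,M_{-1/3}\,dt\le C.$$
The moment $M_{1/3}$ is nonincreasing by (7). Since $Q(t,q)\le Q(t,\infty)$, the quantity $\int e^{-qx}d\mu^T_t$ is nonincreasing in $t$. Integrating it against $q^{-2/3}dq$ shows that $M_{-1/3}$ is nonincreasing too.

As $M_{1/3}(\mu^T_1)\to M_{1/3}(g_\rho)>0$, we conclude that $M_{-1/3}(\mu^T_1)\le C$ for large $T$. Hence (5) extends to all $s\in(-\frac13,\rho)$.

**Finite mass.** If $\int x\,d\mu_0=1$, take $\rho=1$ and $\lambda(t)=t$. Since $B(t,q)\le q$, we have $M_1(S_{t,t}\mu_t)\le1=M_1(g_1)$. Together with (5), this gives weak convergence for $s=1$.

**The rate.** We may assume $\frac43<s<\frac53=\rho_1$. Then $|B_{\mu_0}(q)-q|\le C|q|^s$ for $\operatorname{Re}q>0$. Applying (12) to both $\mu$ and $\mu^*$, their difference satisfies
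$$|D(t,q)|\le C(1+t^{s-1})|q|^s.$$
So (19) holds. Take $\eta=1$, for which $\zeta=\frac13$. The integrand of $\mathcal E(\mu_1,\mu^*_1)$ is $O(q^{2s-11/3})$ at $0$ and $O(q^{-8/3})$ at infinity, so this quantity is finite. Proposition 9 and (24) give
$$\mathcal E(S_{t,t}\mu_t,g_1)\le Ct^{-1/3}\qquad(t\ge1).$$
Finally, the weight $w=1/\bar A_{1/3}$ of this pair is bounded below, because $A_{1/3}\le M_{1/3}\le C$ by (11). This proves the stated rate. ∎
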